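# Global well-posedness and scattering for the 4D energy-critical Schrödinger equation with large rough data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing cubic Schrödinger equation in $\mathbb R^4$ is globally well posed and scatters in the modulation space $M^s_{2,1}$ for every $s\ge 11/12$. The data may be arbitrarily large, and no symmetry or randomization is assumed. For $s<1$ they have in general infinite energy and lie below the scaling regularity. The proof combines a space-time estimate whose weight solves a Monge–Ampère equation with bilinear estimates for the frequency-uniform decomposition.

## 1 Introduction

We study the Cauchy problem for the nonlinear Schrödinger equation (NLS)
$$
{\rm i}u_t+\Delta u=F(u):=|u|^2u,\qquad u(0,x)=u_0(x),\qquad x\in\mathbb R^4. \tag{1.1}
$$
Smooth solutions conserve the mass $\|u\|_2^2$ and the energy $\|\nabla u\|_2^2+\frac12\|u\|_4^4$. The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves the energy, so $H^s$ is supercritical for $s<1$.

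Modulation spaces allow one to go below scaling when the data are small. Wang and Hudzik [27] obtained global solutions of (1.1) for small data in $M^0_{2,1}$. Wang [26] showed that the solution map is not $C^3$ in $M^s_{2,1}$ for $s<0$, and he found the corresponding sharp index for
$$
{\rm i}u_t-\Delta_\pm u=\vec\lambda\cdot\nabla(|u|^{2\kappa}u)+\mu|u|^{2\nu}u ,
$$
a family which contains (1.1). The small data problem for non-elliptic Schrödinger maps, also considered in [26], has since been solved in the critical Sobolev space [28].

Whether smallness can be removed for NLS in modulation spaces was asked by Ruzhansky, Sugimoto and Wang [19]. There are positive answers for the cubic equation on the line [7, 14, 18], which is subcritical with respect to the mass. For energy-critical equations, local results were obtained in [21].

For large data of finite energy, (1.1) was solved by Bourgain [5] in the radial case and by Ryckman and Visan [20] in general, following the 3D work [8]. Below the energy space, almost sure scattering is known for randomized radial data [9, 12] and for general data under finer randomizations [23, 24]. Deterministic large supercritical solutions of related equations were constructed in [1, 2] from radial incoming or outgoing data. For the 3D cubic equation, the large data theory now covers $H^s$ for all $s$ above the scaling index [25].

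Here we remove the smallness condition for (1.1) in a range of modulation spaces which reaches below the scaling index.

### 1.1 Notation

We write $a\lesssim b$ if $a\le Cb$, and $S(t)=e^{{\rm i}t\Delta}$. The *spectrum* of a function is the support of its Fourier transform in $x$.

Let $\sigma_k=\sigma(\cdot-k)$, $k\in\mathbb Z^4$, be a smooth partition of unity with $\operatorname{supp}\sigma\subset[-1,1]^4$. Put
$$
\Box_k=\mathscr F^{-1}\sigma_k\mathscr F,\qquad \|f\|_{M^s_{p,1}}=\sum_{k\in\mathbb Z^4}\langle k\rangle^s\|\Box_kf\|_p .
$$

The letters $N,K,K',Q$ denote dyadic numbers $\ge1$. The operator $P_{\le N}$ has symbol $\chi(\xi/N)$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=1$ for $|\xi|\le1$ and $\chi=0$ for $|\xi|\ge2$. We set $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge 2$, and
$$
\|f\|_B=\sum_NN^{1/2}\|P_Nf\|_2 .
$$
Then $\|f\|_B\lesssim\|f\|_{M^{1/2}_{2,1}}$ and $\|f\|_B^2\lesssim\|f\|_2\|f\|_{H^1}$.

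Repeated coordinate indices are summed, and $A:A'=A_{ab}A'_{ab}$ for matrices.

### 1.2 Main results

**Theorem 1.1.** *Let $s\ge11/12$ and $u_0\in M^s_{2,1}(\mathbb R^4)$. Then (1.1) has a unique solution $u\in C(\mathbb R,M^s_{2,1})$, and there are $u_\pm\in M^s_{2,1}$ such that*
$$
\lim_{t\to\pm\infty}\|u(t)-S(t)u_\pm\|_{M^s_{2,1}}=0 .
$$
*If $\|u_0\|_{M^{11/12}_{2,1}}\le\Lambda$, then*
$$
\|u\|_{L^\infty_tM^s_{2,1}\cap L^2_tM^s_{\infty,1}}+\|F(u)\|_{L^1_tM^s_{2,1}}\le C(s,\Lambda)\|u_0\|_{M^s_{2,1}}, \tag{1.2}
$$
$$
\|u\|_{L^6_{t,x}}+\|u-S(t)u_0\|_{L^\infty_tH^1}\le C(\Lambda). \tag{1.3}
$$
*The solution map is Lipschitz from bounded subsets of $M^s_{2,1}$ into $L^\infty(\mathbb R,M^s_{2,1})$.*

**Corollary 1.2.** *For $s\ge11/12$, the maps $u_0\mapsto u_\pm$ and the scattering operator $u_-\mapsto u_+$ are homeomorphisms of the whole space $M^s_{2,1}(\mathbb R^4)$.*

For example, Theorem 1.1 applies to every multiple of
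$$
\sum_{m\ge1}m^{-2}\,2^{-11m/12}\,S(-t_m)\big(e^{{\rm i}2^mx_1}\varphi\big),\qquad 0\ne\widehat\varphi\in C_c^\infty ,
$$
where the times $t_m$ are arbitrary. This function belongs to no $H^r$ with $r>11/12$. Its free evolution sends wave packets of unbounded energy through the origin at the times $t_m$.

Theorem 1.1 does not follow from [20] by perturbation. The high frequency part $u_0-P_{\le N}u_0$ is only polynomially small in $N$, while the energy of $P_{\le N}u_0$ may grow like a power of $N$. The bounds of [20] would require a far smaller error.

We do not expect $11/12$ to be optimal, and the range $0\le s<11/12$ is not settled here. The proof uses both ellipticity and the defocusing sign, so it gives no large data result for the derivative or non-elliptic equations of [26].

### 1.3 Strategy of the proof

Write $u=z+v$ with $z=S(t)u_0$. As in [12, 17], we estimate the modified energy $\|\nabla v\|_2^2+\frac12\|u\|_4^4$. Its growth is governed by
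$$
\big\||u|^2\nabla z\big\|_{L^1_tL^2_x}. \tag{1.4}
$$
The piece $\Box_kz$ travels with velocity $2k$, so its product with $u$ gains a factor $|k|^{-1/2}$ in $L^2_{t,x}$. To use part of this gain in (1.4), we need $u\in L^p_x$ for some $p>4$, which the energy does not provide. For randomized radial data this difficulty is met in [9, 12] by Morawetz estimates centered at the origin.

We use instead a translation invariant bound for $\|u\|_{L^{9/2}_{t,x}}$. It is the Schrödinger counterpart of Serre's estimate for gas dynamics [22], and the idea of testing the conservation laws against a solution of a Monge–Ampère equation is his. We prove it with only half a derivative on the right-hand side, so that it does not involve the energy of $z$. This bounds the modified energy. Comparison with finite energy solutions, as in [3, 9, 12], then gives (1.3).

A second argument is needed for (1.2), since $H^1(\mathbb R^4)$ is more than one derivative away from the algebra $M^0_{2,1}$. We show that $u$ differs from a small solution by a function with $5/3$ derivatives in $L^2$. Because $5/3>3/2$, the bilinear gain then makes the estimate in $M^s_{2,1}$ linear.

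## 2 Space-time estimate via the Monge–Ampère equation

Let $\mathbb T_L=\mathbb R^4/L\mathbb Z^4$ with $L\ge1$. We use the following known result.

**Proposition 2.1** ([16], see also [6]). *Let $g\in C^\infty(\mathbb T_L)$ be positive with mean value $1$. There is a unique $\psi\in C^\infty(\mathbb T_L)$ with mean value zero such that*
$$
A:={\rm Id}+\nabla^2\psi>0,\qquad \det A=g .
$$

Write $A^{-1}=(A^{ab})$. The cofactor matrix of a Hessian is divergence free, so
$$
\partial_a(gA^{ab})=0. \tag{2.1}
$$
Hence the linearized operator is $\partial_a(gA^{ab}\partial_b\,\cdot)$. It is an isomorphism from $C^{m+2,\alpha}$ to $C^{m,\alpha}$ on functions of mean value zero. By the implicit function theorem, $\psi$ depends smoothly on any parameter on which $g$ depends smoothly.

Also, $\partial_a\psi$ vanishes somewhere in each period of every line parallel to the $x_a$-axis, and its derivative along this line exceeds $-1$. Therefore
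$$
|\partial_a\psi|\le L,\qquad a=1,\dots,4. \tag{2.2}
$$

The next lemma shows that the dispersive part of the momentum flux has a good sign. Integrations by parts of this kind appear in the regularity theory of optimal transport; cf. [15].

**Lemma 2.2.** *With $g$ and $A$ as above,*
$$
-\int_{\mathbb T_L}g\,A:\nabla^2\log g\;dx\ge0 .
$$

**Proof.** Differentiating $\log g=\log\det A$ twice, and using $\partial_c\partial_dA_{ab}=\partial_a\partial_bA_{cd}$, we get
$$
\partial_c\partial_d\log g=A^{ab}\partial_a\partial_bA_{cd}-G_{cd},\qquad G_{cd}=\operatorname{tr}\big(A^{-1}\partial_cA\,A^{-1}\partial_dA\big).
$$
Here $G$ is the Gram matrix of the symmetric matrices $A^{-1/2}(\partial_cA)A^{-1/2}$, so $A:G\ge0$. By (2.1),
$$
-\int g\,A:\nabla^2\log g=\int gA^{ab}\,\partial_aA_{cd}\,\partial_bA_{cd}+\int g\,A:G\ \ge0. \qquad\Box
$$

**Proposition 2.3.** *Let $u\in C([0,T],H^\infty)$ solve (1.1). Then, with an absolute constant,*
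$$
\int_0^T\!\!\int_{\mathbb R^4}|u|^{9/2}\,dxdt\lesssim\|u_0\|_2^{1/2}\sup_{0\le t\le T}\|u(t)\|_B^2 . \tag{2.3}
$$

**Proof.** We may assume that $M:=\|u_0\|_2^2>0$. Put
$$
\rho=|u|^2,\qquad j=2\operatorname{Im}(\bar u\nabla u),\qquad\Sigma_{ab}=4\operatorname{Re}(\partial_a\bar u\,\partial_bu).
$$
The local conservation laws of mass and momentum are
$$
\rho_t+\operatorname{div}j=0,\qquad j_t+\operatorname{div}\Sigma+\nabla(\rho^2-\Delta\rho)=0. \tag{2.4}
$$

*Step 1. The weight.* Let $f^L=\sum_{m\in\mathbb Z^4}f(\cdot+Lm)$. All derivatives of $\rho$, $j$, $\Sigma$ and $\rho^2$ lie in $C([0,T],L^1)$, so their periodizations are smooth. Set
$$
r=\rho^L+ML^{-4}>0 .
$$
Its mean value $\bar r=2ML^{-4}$ does not depend on $t$.

For $\xi\in\mathbb R^4$ we have $\xi\cdot(\nabla\rho+{\rm i}j)=2\bar u\,\xi\cdot\nabla u$. The Cauchy–Schwarz inequality in $m$ therefore gives the matrix inequality
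$$
r\,\Sigma^L\ge j^L\otimes j^L+\nabla r\otimes\nabla r. \tag{2.5}
$$
Let $\psi(t)$ and $A(t)$ be given by Proposition 2.1 with $g=r(t)/\bar r$, and define
$$
\mathcal I(t)=\int_{\mathbb T_L}\nabla\psi\cdot j^L\,dx=\int_{\mathbb R^4}\nabla\psi\cdot j\,dx .
$$

*Step 2. The derivative of $\mathcal I$.* On the torus, $\int\Delta\psi\,\Delta r=\int A:\nabla^2r$. Hence (2.4) gives
$$
\mathcal I'=\int_{\mathbb T_L}\Big(\nabla\psi_t\cdot j^L+A:\Sigma^L-A:\nabla^2r\Big)+\int_{\mathbb R^4}\rho^2\operatorname{tr}A-\int_{\mathbb R^4}\big(\operatorname{tr}\Sigma+4\rho^2\big). \tag{2.6}
$$
We claim that the first integral is nonnegative. Differentiating $r=\bar r\det A$ in time and using (2.1), we find
$$
\operatorname{div}(rA^{-1}\nabla\psi_t)=r_t=-\operatorname{div}j^L .
$$
Multiplication by $\psi_t$ and the Cauchy–Schwarz inequality yield
$$
\Theta:=\int rA^{-1}\nabla\psi_t\cdot\nabla\psi_t=-\int\nabla\psi_t\cdot j^L\le\Theta^{1/2}\Big(\int\frac{Aj^L\cdot j^L}{r}\Big)^{1/2}.
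$$
Thus $\int\nabla\psi_t\cdot j^L\ge-\int r^{-1}Aj^L\cdot j^L$. By (2.5), the first integral in (2.6) is at least
$$
\int A:\Big(\frac{\nabla r\otimes\nabla r}{r}-\nabla^2r\Big)=-\int r\,A:\nabla^2\log r .
$$
This is nonnegative by Lemma 2.2, which proves the claim.

*Step 3. The limit $L\to\infty$.* By the arithmetic–geometric mean inequality,
$$
\operatorname{tr}A\ge4(r/\bar r)^{1/4}\ge4L(2M)^{-1/4}\rho^{1/4}.
$$
By (2.2), the field $X=\nabla\psi/L$ satisfies the hypotheses of Lemma A.1 in the appendix. Hence $|\mathcal I(t)|\lesssim L\|u(t)\|_B^2$. Integrating (2.6) and dividing by $L$, we obtain
$$
M^{-1/4}\int_0^T\!\!\int\rho^{9/4}\lesssim\sup_{0\le t\le T}\|u(t)\|_B^2+\frac1L\int_0^T\!\!\int\big(|\nabla u|^2+|u|^4\big).
$$
Letting $L\to\infty$ gives (2.3). $\Box$

## 3 Linear and bilinear estimates

We use the spaces $U^p$ and $V^2$ adapted to $S(t)$; see [10, Section 2].

- $U^p$ is the atomic space whose atoms are $\sum_m1_{[t_{m-1},t_m)}S(t)f_m$ with $\sum_m\|f_m\|_2^p=1$.
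- $V^2$ consists of the right continuous $\phi$ for which $S(-t)\phi(t)$ vanishes at $-\infty$ and has finite $2$-variation in $L^2$.

We write $U=U^2$ and $V=V^2$. For $J=[a,b)$ we put $\|f\|_{U(J)}=\|1_Jf\|_U$. Bounded Fourier multipliers in $x$ and multiplication by $1_J$ act boundedly on $U$ and $V$. Moreover, $U\subset V\subset U^p$ for $p>2$.

**Proposition 3.1** (Strichartz estimates and duality, [10, 11]). *Let $2\le q\le\infty$ and $1/q+2/p=1$. Then $U\subset L^q_tL^p_x$, and $V\subset L^q_tL^p_x$ if $q>2$. If $f$ has spectrum in a ball of radius $R$, then*
$$
\|f\|_{L^2_tL^\infty_x\cap L^4_tL^8_x\cap L^6_{t,x}}\lesssim R\|f\|_U. \tag{3.1}
$$
*If $({\rm i}\partial_t+\Delta)f=G\in L^1(J,L^2)$, then*
$$
\|f\|_{U(J)}\lesssim\|f(a)\|_2+\sup_{\|\phi\|_V\le1}\Big|\int_J\!\int G\bar\phi\,dxdt\Big|\lesssim\|f(a)\|_2+\|G\|_{L^1_tL^2_x+L^{3/2}_{t,x}}. \tag{3.2}
$$

Estimate (3.1) follows from the first assertion by Bernstein's inequality.

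**Proposition 3.2** (Bilinear estimates). *Let $f$ have spectrum in $\{|\xi-\xi_0|\le R\}$ and let $g$ have spectrum in $\{|\xi-\xi_0|\ge D\}$, where $D\ge0$. Then*
$$
\|fg\|_{L^2_{t,x}}\lesssim R\,(1+D/R)^{-1/2}\|f\|_U\|g\|_U, \tag{3.3}
$$
$$
\|fg\|_{L^2_{t,x}}\lesssim R\,(1+D/R)^{-1/3}\|f\|_U\|g\|_V. \tag{3.4}
$$

**Proof.** For $D\le8R$, use (3.1) and $V\subset L^\infty_tL^2_x$.

Let $D>8R$. By Galilean invariance we may take $\xi_0=0$. For free solutions, (3.3) is Bourgain's bilinear estimate [4, 13], with constant $R^{3/2}D^{-1/2}$. It passes to atoms and hence to $U$.

Now fix $f$ with $\|f\|_U=1$, and let $P$ be the Fourier projection onto $\{|\xi|\ge D\}$. The map $g\mapsto fPg$ sends $U^2$ into $L^2_{t,x}$ with norm $O(R(R/D)^{1/2})$. By (3.1) and the inclusion $U^4\subset L^4_tL^{8/3}_x$, it sends $U^4$ into $L^2_{t,x}$ with norm $O(R)$. By the interpolation result [10, Proposition 2.20], its norm on $V$ is $O\big(R(R/D)^{1/2}\log(D/R)\big)$. This implies (3.4). $\Box$

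The left-hand sides of (3.3) and (3.4) depend only on $|f|$ and $|g|$. We therefore omit complex conjugates in the products below.

For $s\ge0$ define
$$
\|f\|_{Y^s(J)}=\sum_k\langle k\rangle^s\|\Box_kf\|_{U(J)} .
$$
Proposition 3.1 and Minkowski's inequality give, on $J$,
$$
\|f\|_{L^\infty_tM^s_{2,1}\cap L^2_tM^s_{\infty,1}}\lesssim\|f\|_{Y^s}\lesssim\|f(a)\|_{M^s_{2,1}}+\|({\rm i}\partial_t+\Delta)f\|_{L^1_tM^s_{2,1}}. \tag{3.5}
$$
A product of three $\Box$-pieces has spectrum in a ball of radius $O(1)$. Hence we have the standard estimates (cf. [27])
$$
\|f_1f_2f_3\|_{M^s_{2,1}}\lesssim\|f_1\|_{M^s_{\infty,1}}\|f_2\|_{M^s_{\infty,1}}\|f_3\|_{M^s_{2,1}},\qquad\|F(f)\|_{L^1_tM^s_{2,1}}\lesssim\|f\|_{Y^0}^2\|f\|_{Y^s}. \tag{3.6}
$$
Finally, if $f$ has spectrum in a ball of radius $R\ge1$, the Cauchy–Schwarz inequality gives
$$
\|f\|_{M^0_{2,1}}\lesssim R^2\|f\|_2 . \tag{3.7}
$$

## 4 Bounds in the energy space

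Let $\|f\|_W=\|\nabla f\|_{L^6_tL^{12/5}_x}$, so that $\|f\|_{L^6_{t,x}}\lesssim\|f\|_W$.

**Proposition 4.1** ([20]). *For $h_0\in\dot H^1(\mathbb R^4)$, equation (1.1) has a global solution $h$ with $h(0)=h_0$ and $\|h\|_{W(\mathbb R)}\le C(\|\nabla h_0\|_2)$, where $C(\cdot)$ is nondecreasing. If $h_0\in H^\infty$, then $h\in C(\mathbb R,H^\infty)$.*

In Sections 4 and 5 we assume that
$$
u_0\in H^\infty,\qquad\|u_0\|_{M^{11/12}_{2,1}}\le\Lambda .
$$
Let $u$ be the global smooth solution, $z=S(t)u_0$ and $v=u-z$. Norms are taken on $[0,T)$ unless another interval is indicated, and they are all finite. Implicit constants may depend on $\Lambda$, but not on $T$ or otherwise on $u_0$.

**Lemma 4.2.** *We have*
$$
\|v\|_{L^\infty_tH^1}+\|u\|_{L^\infty_tL^4_x}+\|u\|_U+\big\||u|^2\nabla z\big\|_{L^1_tL^2_x}\lesssim1 .
$$

**Proof.** Put
$$
E(t)=\|\nabla v(t)\|_2^2+\tfrac12\|u(t)\|_4^4,\qquad\mathcal E=1+\sup_{0\le t\le T}E(t).
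$$
Conservation of mass gives $\|v\|_2\lesssim1$. Hence $\|u(t)\|_B\le\|z(t)\|_B+\|v(t)\|_B\lesssim\mathcal E^{1/4}$. By (2.3) and (3.2),
$$
\|u\|_{L^{9/2}_{t,x}}\lesssim\mathcal E^{1/9},\qquad\|u\|_{L^2_tL^4_x}\lesssim\|u\|_U\lesssim1+\|u\|_{L^{9/2}_{t,x}}^3\lesssim\mathcal E^{1/3}. \tag{4.1}
$$

Let $\zeta$ be a free solution with spectrum in $k+[-1,1]^4$ and $\|\zeta(0)\|_2=1$. Write $u=u'+u''$, where $u'$ is the Fourier projection of $u$ onto $\{|\xi-k|<|k|/2\}$. Then
$$
\|u'\|_{L^\infty_tL^2_x}\lesssim\langle k\rangle^{-1/2}\mathcal E^{1/4}.
$$
We estimate $u'\zeta$ by (3.1) and $u''\zeta$ by (3.3). This gives
$$
\|u\zeta\|_{L^2_{t,x}}\lesssim\langle k\rangle^{-1/2}\mathcal E^{1/3}. \tag{4.2}
$$
By Hölder's inequality, (4.1) and (4.2),
$$
\big\||u|^2\zeta\big\|_{L^1_tL^2_x}\le\|u\zeta\|_{L^2_{t,x}}^{1/6}\,\|\zeta\|_{L^2_tL^\infty_x}^{5/6}\,\|u\|_{L^{9/2}_{t,x}}^{3/2}\,\|u\|_{L^2_tL^4_x}^{1/3}\lesssim\langle k\rangle^{-1/12}\mathcal E^{1/3}. \tag{4.3}
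$$
Indeed, the exponents add up to $\frac1{12}+\frac5{12}+\frac13+\frac16=1$ in time and to $\frac1{12}+\frac13+\frac1{12}=\frac12$ in space. The power of $\mathcal E$ is $\frac1{18}+\frac16+\frac19=\frac13$.

We apply (4.2) and (4.3) to $\nabla\Box_kz$, whose $L^2$ norm is $O(\langle k\rangle\|\Box_ku_0\|_2)$, and sum over $k$:
$$
\|u\nabla z\|_{L^2_{t,x}}+\big\||u|^2\nabla z\big\|_{L^1_tL^2_x}\lesssim\mathcal E^{1/3}\sum_k\langle k\rangle^{11/12}\|\Box_ku_0\|_2\lesssim\mathcal E^{1/3}. \tag{4.4}
$$

Since $-\Delta v+F(u)={\rm i}v_t$ and $z_t={\rm i}\Delta z$, we have
$$
E'(t)=2\operatorname{Re}\langle-\Delta v+F(u),v_t\rangle+2\operatorname{Re}\langle F(u),z_t\rangle=2\operatorname{Re}\langle F(u),{\rm i}\Delta z\rangle .
$$
Integrating by parts,
$$
|E'(t)|\le6\int|u|^2\big(|\nabla v|+|\nabla z|\big)|\nabla z|\,dx .
$$
Also $E(0)=\frac12\|u_0\|_4^4\lesssim1$. It follows from (4.4) that
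$$
\mathcal E\lesssim1+\mathcal E^{5/6}+\mathcal E^{2/3}.
$$
Hence $\mathcal E\lesssim1$. The remaining bounds follow from (4.1) and (4.4). $\Box$

**Lemma 4.3.** *We have* $\|u\|_{L^6_{t,x}}+\|v\|_U+\|\nabla v\|_U\lesssim1$.

**Proof.** The function $v$ solves ${\rm i}v_t+\Delta v=F(v)+e$, where $e=F(u)-F(v)$. Denoting by $F'$ the real derivative of $F$, we write $\nabla e=e_1+e_2$ with
$$
e_1=F'(u)\nabla z,\qquad e_2=\big(F'(u)-F'(v)\big)\nabla v .
$$
By Lemma 4.2 and (3.1), $\|e_1\|_{L^1_tL^2_x}\lesssim1$ and
$$
\|e_2\|_{L^2_tL^{4/3}_x}\lesssim\|z\|_{L^2_tL^\infty_x}\big(\|u\|_{L^\infty_tL^4_x}+\|v\|_{L^\infty_tL^4_x}\big)\|\nabla v\|_{L^\infty_tL^2_x}\lesssim1 .
$$
Given $0<\varepsilon<1$, divide $[0,T)$ into $O(\varepsilon^{-2})$ intervals on which both norms are at most $\varepsilon$.

Let $J=[a,b)$ be one of these intervals, and let $h$ solve (1.1) with $h(a)=v(a)$. By Proposition 4.1, $\|h\|_W\lesssim1$. Divide $J$ into intervals $J_m=[t_m,t_{m+1})$, $1\le m\le m_0$, on which $\|h\|_{W(J_m)}\le\eta$. Here $\eta$ is a small absolute constant, and $m_0\lesssim1$ independently of $\varepsilon$.

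Put $d=v-h$. We have $\|\nabla(f_1f_2f_3)\|_{L^2_tL^{4/3}_x}\le C\prod_i\|f_i\|_W$. The inhomogeneous Strichartz estimates [11] therefore give, on $J_m$,
$$
\|d\|_W+\|\nabla d\|_{L^\infty_tL^2_x}\le C_0\Big(\|\nabla d(t_m)\|_2+(\eta+\|d\|_W)^2\|d\|_W+\varepsilon\Big),
$$
where $C_0\ge1$ is absolute. Choose $\varepsilon$ so that $(4C_0)^{m_0}\varepsilon\le\eta$. By continuity and induction on $m$, the left-hand side is at most $(4C_0)^m\varepsilon$.

Summing over all the intervals, we get $\|v\|_W\lesssim1$. Hence $\|u\|_{L^6_{t,x}}\lesssim1$ by (3.1), and $\|\nabla v\|_{L^3_{t,x}}\lesssim1$ by the Strichartz estimates. Finally, (3.2) gives
$$
\|\nabla v\|_U\lesssim\|u\|_{L^6_{t,x}}^2\|\nabla v\|_{L^3_{t,x}}+\big\||u|^2\nabla z\big\|_{L^1_tL^2_x}\lesssim1,
$$
and $\|v\|_U\le\|u\|_U+\|z\|_U\lesssim1$. $\Box$

## 5 Bounds in modulation spaces

Let $y$ be the solution of (1.1) with data $y_0=u_0-P_{\le N_0}u_0$. Then
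$$
\|y_0\|_{M^{11/12}_{2,1}}\le\Lambda,\qquad\|y_0\|_{M^0_{2,1}}\le C\Lambda N_0^{-11/12}.
$$
By (3.5) and (3.6), the continuous function $\alpha(T)=\|F(y)\|_{L^1([0,T),M^0_{2,1})}$ satisfies
$$
\alpha\le C\big(\|y_0\|_{M^0_{2,1}}+\alpha\big)^3
$$
with an absolute constant. We can therefore fix $N_0=N_0(\Lambda)$ so that $\|y\|_{Y^0}$ is less than a small absolute constant. A second application of (3.5) and (3.6) bounds $y$ in $Y^{11/12}$.

Put $w=u-y$. Then
$$
w=(u-S(t)u_0)-(y-S(t)y_0)+S(t)P_{\le N_0}u_0 ,
$$
and Lemma 4.3 applies to both $u$ and $y$. Writing $y_k=\Box_ky$ and $w_K=P_Kw$, we obtain
$$
\sum_k\langle k\rangle^{11/12}\|y_k\|_U\lesssim1,\qquad\|w_K\|_U\lesssim K^{-1},\qquad\|y\|_{L^6_{t,x}}+\|w\|_{L^6_{t,x}}\lesssim1. \tag{5.1}
$$

**Lemma 5.1.** *We have* $\|w_N\|_U\lesssim N^{-5/3}$ *for all $N$.*

**Proof.** By (5.1) we only need to consider $N\ge2^{20}$. Let $w^{\rm lo}=P_{\le2^{-10}N}w$. Then
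$$
({\rm i}\partial_t+\Delta)w=\big[F(y+w^{\rm lo})-F(y)\big]+\big[F(y+w)-F(y+w^{\rm lo})\big]=:G_1+G_2 .
$$

**Step 1.** We show that for $\|\phi\|_V\le1$ and $\phi_N=P_N\phi$,
$$
\Big|\iint G_1\overline{\phi_N}\,dxdt\Big|\lesssim N^{-5/3}. \tag{5.2}
$$
The term which is cubic in $w^{\rm lo}$ does not contribute. In the other terms all frequencies $K,K'$ of $w$ are at most $2^{-10}N$.

*Case a: products $w_{K'}w_Ky_k$ with $K'\le K$.* Such a product contributes only if $|k|\ge N/4$. By (3.3), (3.4) and (5.1), its contribution is at most
$$
\|w_Ky_k\|_{L^2_{t,x}}\|w_{K'}\phi_N\|_{L^2_{t,x}}\lesssim N^{-1/2}K^{-1}(K'/N)^{1/3}\|y_k\|_U .
$$
The sum over $K'$, $K$ and $k$ is $O(N^{-1/2-1/3-11/12})=O(N^{-7/4})$.

The remaining products are $w_Ky_ly_k$ with $|l|\le|k|$. They contribute only if $|k|\ge N/8$, and then $2K\le|k|/64$. Each contribution is at most
$$
\|w_Ky_k\|_{L^2_{t,x}}\|y_l\phi_N\|_{L^2_{t,x}}\lesssim|k|^{-1/2}K^{-1}\|y_l\|_U\|y_k\|_U. \tag{5.3}
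$$

*Case b: $|k-l|\le|k|/100$.* For any placement of the conjugates, the spectrum of the product lies within distance $|k|/10$ of $\{0,2k,-2k\}$. We may therefore restrict $\phi_N$ to $\{|\xi-l|\ge|k|/2\}$. By (3.4), this improves (5.3) by a factor $N^{-1/3}$.

*Case c: $|k-l|>|k|/100$.* Besides (5.3), we have the bound
$$
\|y_ly_k\|_{L^2_{t,x}}\|w_K\phi_N\|_{L^2_{t,x}}\lesssim|k|^{-1/2}(K/N)^{1/3}\|y_l\|_U\|y_k\|_U ,
$$
and $\sum_K\min\big(K^{-1},(K/N)^{1/3}\big)\lesssim N^{-1/4}$.

Cases b and c together thus contribute at most a constant times
$$
N^{-1/4}\sum_l\|y_l\|_U\sum_{|k|\ge N/8}|k|^{-1/2}\|y_k\|_U\lesssim N^{-1/4-1/2-11/12}=N^{-5/3}.
$$
This proves (5.2).

**Step 2.** For $J=[a,b)\subset[0,T)$ let
$$
\beta(J)=\sup_NN^{5/3}\|w_N\|_{U(J)},\qquad\eta(J)=\|y\|_{L^6(J\times\mathbb R^4)}+\|w\|_{L^6(J\times\mathbb R^4)} .
$$
By Hölder's inequality,
$$
\|G_2\|_{L^{3/2}(J\times\mathbb R^4)}\lesssim\eta(J)^2\|w-w^{\rm lo}\|_{L^3(J\times\mathbb R^4)}\lesssim\eta(J)^2N^{-5/3}\beta(J).
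$$
We combine this with (3.2) and with (5.2) applied to $1_J\phi$:
$$
\beta(J)\lesssim\sup_NN^{5/3}\|w_N(a)\|_2+1+\eta(J)^2\beta(J).
$$
By (5.1), $[0,T)$ is a union of $O(1)$ intervals on which the last term can be absorbed. Since $w(0)=P_{\le N_0}u_0$, iteration over these intervals proves the lemma. $\Box$

**Lemma 5.2.** *For every $s\ge0$,*
$$
\|u\|_{Y^s}+\|F(u)\|_{L^1_tM^s_{2,1}}\le C(s,\Lambda)\|u_0\|_{M^s_{2,1}} .
$$

**Proof.** For $J\subset[0,T)$ put
$$
\mathcal N(J)=\sum_l\|y_l\|_{L^2(J,L^\infty)}+\sum_KK^{1/2}\|w_K\|_{L^2(J,L^\infty)} .
$$
By (3.1), (5.1) and Lemma 5.1, $\mathcal N([0,T))\lesssim1+\sum_KK^{-1/6}\lesssim1$. We claim that
$$
\|F(u)\|_{L^1(J,M^s_{2,1})}\lesssim\mathcal N(J)\|u\|_{Y^s(J)}. \tag{5.4}
$$

All norms in the proof of (5.4) are taken on $J$. Decompose the three factors of $F(u)$ dyadically, and let $N$ be the largest frequency. Split a factor of frequency $N$ into the pieces $h=\Box_kP_Nu$, where $\langle k\rangle\sim N$. Write each of the other two factors as
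$$
P_Ku=w_K+\sum_lP_Ky_l,\qquad K\le N .
$$
Every resulting product has spectrum in $\{|\xi|\lesssim\langle k\rangle\}$, and each unit cube meets $O(1)$ dyadic shells. It therefore suffices to show that, for fixed $h$, the $L^1_tM^0_{2,1}$ norms of the products add up to $O(\mathcal N(J)\|h\|_U)$. We suppress the harmless operator $P_K$ in front of $y_l$.

*Case a: two factors $y$.* We have
$$
\sum_{l,l'}\|y_ly_{l'}h\|_{L^1_tM^0_{2,1}}\lesssim\mathcal N(J)^2\|h\|_{L^\infty_tL^2_x}\lesssim\mathcal N(J)\|h\|_U .
$$

For the other cases, let $w_{K,Q}$ be the Fourier projection of $w_K$ onto $\{Q\le\langle\xi-k\rangle<2Q\}$. For any placement of the conjugates, $w_{K,Q}h$ has spectrum in a ball of radius $O(\min(K,Q))$. By (3.3) and Lemma 5.1,
$$
\|w_{K,Q}h\|_{L^2_{t,x}}\lesssim Q^{-1/2}K^{-5/3}\|h\|_U .
$$
Note also that $\sum_Q\min(K,Q)^2Q^{-1/2}\lesssim K^{3/2}$.

*Case b: one factor $y$ and one factor $w$.* By (3.7),
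$$
\|y_lw_Kh\|_{L^1_tM^0_{2,1}}\lesssim\sum_Q\min(K,Q)^2\|y_l\|_{L^2_tL^\infty_x}\|w_{K,Q}h\|_{L^2_{t,x}}\lesssim K^{-1/6}\|y_l\|_{L^2_tL^\infty_x}\|h\|_U .
$$

*Case c: two factors $w$, with $K'\le K$.* Again by (3.7),
$$
\begin{aligned}
\|w_{K'}w_Kh\|_{L^1_tM^0_{2,1}}&\lesssim\sum_Q\big(K'^2+\min(K,Q)^2\big)\|w_{K'}\|_{L^2_tL^\infty_x}\|w_{K,Q}h\|_{L^2_{t,x}}\\
&\lesssim K^{-1/6}K'^{1/2}\|w_{K'}\|_{L^2_tL^\infty_x}\|h\|_U .
\end{aligned}
$$
Summation over $l$, $K$ and $K'$ proves (5.4).

For disjoint intervals $J_m\subset[0,T)$, Minkowski's inequality gives
$$
\sum_m\mathcal N(J_m)^2\le\mathcal N([0,T))^2 .
$$
Moreover, $\mathcal N(J)$ is continuous in the endpoints of $J$. Hence, for any $0<\delta<1$, the interval $[0,T)$ is a union of $O(\delta^{-2})$ intervals $J=[a,b)$ with $\mathcal N(J)\le\delta$. If $\delta=\delta(s,\Lambda)$ is small, (3.5) and (5.4) imply
$$
\|u\|_{Y^s(J)}+\|F(u)\|_{L^1(J,M^s_{2,1})}\lesssim\|u(a)\|_{M^s_{2,1}} .
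$$
Iteration over these intervals completes the proof. $\Box$

## 6 Proof of Theorem 1.1 and Corollary 1.2

**Proof of Theorem 1.1.** The bounds in Lemmas 4.3 and 5.2 do not depend on $T$. By (3.5) and time reversal, (1.2) and (1.3) hold on $\mathbb R$ for all $u_0\in H^\infty$.

If $u$ and $\tilde u$ are two solutions, (3.6) and Gronwall's inequality give
$$
\|u-\tilde u\|_{L^\infty_tM^s_{2,1}}\le\|u_0-\tilde u_0\|_{M^s_{2,1}}\exp\Big(C\|u\|^2_{L^2_tM^s_{\infty,1}}+C\|\tilde u\|^2_{L^2_tM^s_{\infty,1}}\Big). \tag{6.1}
$$
Since $M^s_{2,1}\subset M^s_{\infty,1}$, the same estimate on bounded intervals proves uniqueness in $C(\mathbb R,M^s_{2,1})$.

Now let $u_0\in M^s_{2,1}$. The data $P_{\le N}u_0$ lie in $H^\infty$ and converge to $u_0$ in $M^s_{2,1}$, and their modulation norms do not exceed those of $u_0$. By (1.2) and (6.1), the corresponding solutions converge in $M^s_{2,1}$, uniformly in time. The limit $u\in C(\mathbb R,M^s_{2,1})$ solves (1.1). It satisfies (1.2) and (1.3) by Fatou's lemma, and (6.1) gives the Lipschitz dependence.

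Finally, $F(u)\in L^1(\mathbb R,M^s_{2,1})$, so $u$ scatters to
$$
u_\pm=u_0-{\rm i}\int_0^{\pm\infty}S(-\tau)F(u(\tau))\,d\tau .\qquad\Box
$$

**Proof of Corollary 1.2.** The map $u_0\mapsto u_+$ is continuous by (6.1). It is injective by the same estimate started from a time $t_0\to+\infty$.

Let $u_+\in M^s_{2,1}$ be given, and let $\delta>0$ be small in terms of its norm. By (3.5), there is $T$ such that $\|S(t)u_+\|_{L^2([T,\infty),M^s_{\infty,1})}<\delta$. Consider, on $[T,\infty)$, the set
$$
\Big\{u:\ \|u\|_{L^\infty_tM^s_{2,1}}\le\|u_+\|_{M^s_{2,1}}+1,\quad\|u\|_{L^2_tM^s_{\infty,1}}\le2\delta\Big\}
$$
with the metric of $L^\infty_tM^s_{2,1}$. By (3.5) and (3.6), the map
$$
u\mapsto S(t)u_++{\rm i}\int_t^\infty S(t-\tau)F(u(\tau))\,d\tau
$$
is a contraction of this set. Its fixed point depends continuously on $u_+$, and Theorem 1.1 extends it to $\mathbb R$. Thus $u_0\mapsto u_+$ is onto and has a continuous inverse. Time reversal gives the same conclusion for $u_-$. $\Box$

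## Appendix A. Momentum with a monotone weight

The weight in Section 2 has no uniform pointwise bound on its derivatives. The following lemma needs only a one-sided bound.

**Lemma A.1.** *Let $X$ be a smooth real vector field on $\mathbb R^4$ such that $|X|\le2$, $\nabla X$ is symmetric and $\nabla X\ge-{\rm Id}$. Then, for $f\in H^\infty$,*
$$
\Big|\int X\cdot\bar f\,\nabla f\,dx\Big|\lesssim\|f\|_B^2 .
$$

**Proof.** Since $\nabla X+{\rm Id}\ge0$, we have $|\nabla X+{\rm Id}|\le\operatorname{div}X+4$. By the divergence theorem,
$$
\int_{\mathcal C}|\nabla X|\,dx\lesssim K^{-3} \tag{A.1}
$$
for every cube $\mathcal C$ of side $1/K\le1$.

Write $f_N=P_Nf$. It suffices to prove that
$$
\Big|\int X\cdot\overline{f_K}\,\nabla f_N\,dx\Big|\lesssim(KN)^{1/2}\|f_K\|_2\|f_N\|_2 . \tag{A.2}
$$
For $N\le8K$ this follows from $|X|\le2$.

Let $N\ge16K$. The spectrum of $\overline{f_K}\nabla f_N$ lies in $\{|\xi|\ge N/4\}$, so we may replace $X$ by $\widetilde X=X-P_{\le N/16}X$. Let $\varphi_N$ be the convolution kernel of $P_{\le N/16}$. The field $\widetilde X$ is bounded, so (A.1) gives
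$$
\int_{\mathcal C}|\widetilde X|^2\lesssim\int_{\mathcal C}|\widetilde X|\le\int|\varphi_N(x')|\,|x'|\int_0^1\!\!\int_{\mathcal C-\tau x'}|\nabla X|\,dx\,d\tau\,dx'\lesssim N^{-1}K^{-3}.
$$
Tile $\mathbb R^4$ by such cubes. Sobolev's inequality on each cube and Bernstein's inequality give
$$
\sum_{\mathcal C}\sup_{\mathcal C}|f_K|^2\lesssim K^4\|f_K\|_2^2 .
$$
Hence $\|\widetilde Xf_K\|_2\lesssim(K/N)^{1/2}\|f_K\|_2$, and (A.2) follows from the Cauchy–Schwarz inequality. $\Box$
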